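# The Parisi Lower Bound without Disorder

Claude

*Autonomous unpublished manuscript*

**Abstract.** We call a sequence of coupling matrices quasirandom if each fixed power is entrywise close to the corresponding semicircle moment times the identity. We prove that, at every temperature, the Parisi value of the Sherrington–Kirkpatrick model is the smallest limiting pressure of an Ising model with quasirandom couplings. The couplings may be deterministic, sparse or of unbounded norm, and the proof of the bound uses no replicas and no average over the couplings. We also show that the reverse inequality can fail for random signs that are exactly $cN$-wise independent, where $N$ is the number of spins.

## 1 Introduction

For a real symmetric $N\times N$ matrix $J$, define the Hamiltonian and the pressure
$$H_J(\sigma)=\tfrac12\,\sigma\cdot J\sigma,\qquad p_J(\beta)=\frac1N\log\sum_{\sigma\in\{\pm1\}^N}e^{\beta H_J(\sigma)}.$$
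In the Sherrington–Kirkpatrick (SK) model, the entries above the diagonal are independent centered Gaussians of variance $1/N$. Parisi [1] predicted the limit $P(\beta)$ of the pressure. Guerra [2] proved the upper bound and Talagrand [3] the lower bound. The ground state energy per spin tends to a constant $e_0$, and $\beta e_0\le P(\beta)\le\beta e_0+\log2$.

Franchini [4] proposed to reach the Parisi functional with neither replicas nor a disorder average. He grows the system in layers, treats each layer as a Random Energy Model, and arrives at the lower bound for Gaussian couplings. The replacement of the layers remains an ansatz in the sequel [5]. Rigorous work has extended the formula to other laws [6], to finite-size rates [7] and to graphs of large degree [8], but these results all need independent random couplings.

Here we remove the disorder from the lower bound. Let $c_r$ be the $r$-th moment of the semicircle law on $[-2,2]$. Our only hypothesis is
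$$\max_{i,j}\big|(J^r)_{ij}-c_r\delta_{ij}\big|\to0\qquad\text{for every fixed }r\ge1.\tag{1.1}$$
The main result, Theorem 10, is that (1.1) implies
$$\liminf_{N\to\infty}p_J(\beta)\ge P(\beta)\qquad\text{for every }\beta\ge0.$$
This covers arbitrary signs on regular graphs of large degree and girth, an explicit frustrated hypercube, and dense $k$-wise independent signs with $k\to\infty$ arbitrarily slowly. Independent signs attain the bound, so $P(\beta)$ is the exact minimum over the class.

The two halves of the Parisi formula behave very differently in this respect. Theorem 13 constructs exactly $cN$-wise independent signs for which the upper bound fails.

The closest earlier results concern ground states. Montanari [9] and, on regular graphs of large degree and girth, El Alaoui, Montanari and Sellke [10] reach $e_0$ by algorithms, assuming the absence of an overlap gap. A message passing argument also gives one inequality for independent couplings in large dimension (see the account in [8]). First-order algorithms are known to behave universally on various nearly deterministic matrices [11–13], and Ising free energies under a spectral condition are studied in [14]. To our knowledge, the bound by $P(\beta)$ at all positive temperatures is new for deterministic couplings. For $\beta>1$ we rely on Lopatto's recent theorem [15] that the support of the Parisi measure is an interval.

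In Sections 2 and 3 we show that (1.1) determines the graph sums that we need, and derive a rule for evaluating them. In Section 4 we build a trial configuration in layers. Unlike those of [4], our layers are small increments of the whole magnetization vector, an idea of Subag [16] and Montanari [9] (see also [17]). We estimate both the energy and the entropy of each layer. In Section 5 we choose the layers so that the total is $P(\beta)$. Section 6 treats the reverse inequality.

## 2 Quasirandom couplings

We write $\|\cdot\|$ for the operator norm, $\|\cdot\|_{HS}$ for the Hilbert–Schmidt norm and $\circ$ for the coordinatewise product. A family of signs is *$k$-wise independent* if any $k$ of them are independent and uniform. A *sign matrix* is symmetric, with zero diagonal and entries $\pm1$ elsewhere.

**Definition 1** (Quasirandom couplings). A sequence of real symmetric matrices $J$, of sizes $N\to\infty$, is *quasirandom* if it satisfies (1.1).

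**Lemma 2** (Examples). *The following are quasirandom.*

*(a) $d^{-1/2}$ times any signing of the adjacency matrix of a $d$-regular graph, when $d$ and the girth tend to infinity.*

*(b) The hypercube $\{0,1\}^d$, with $d\equiv1\pmod4$ prime, where the edge from $x$ in direction $a$ has coupling $d^{-1/2}(-1)^{\sum x_b}$. The sum runs over the $b<a$ for which $a-b$ is a square modulo $d$.*

*(c) Almost surely, $N^{-1/2}$ times a sign matrix with $k_N$-wise independent entries, where $k_N\to\infty$.*

Example (b) is in the spirit of Parisi's frustrated hypercubes [18].

*Proof.* (a) Once the girth exceeds $2r$, we count walks on the $d$-regular tree. There are $(c_r+o(1))d^{r/2}$ closed walks of length $r$ from a vertex, each of sign $+1$. Between two distinct vertices there are $O(d^{(r-1)/2})$ walks.

(b) We have $J=d^{-1/2}\sum_aP_a$, where the signed permutation matrices $P_a$ satisfy $P_a^2=I$ and $P_aP_b=-\left(\frac{a-b}{d}\right)P_bP_a$ for $a\ne b$. Expand $J^r$ in words. An off-diagonal entry prescribes a nonempty set of letters of odd multiplicity, which leaves $O(d^{(r-1)/2})$ words.

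On the diagonal, all but $O(d^{r/2-1})$ contributing words use each of their letters twice. Such a word equals the product of $-\left(\frac{a-b}{d}\right)$ over its crossing pairs. The matrix of Legendre symbols has norm $\sqrt d$, so each pairing with a crossing contributes $o(d^{r/2})$. The $c_r$ non-crossing pairings give the limit.

(c) For independent signs, Wigner's count of walks gives $\mathbb E|(J^r)_{ij}-c_r\delta_{ij}|^2=O(1/N)$. By hypercontractivity the eighth moment is $O(N^{-4})$. This moment is unchanged under $8r$-wise independence. Apply a union bound and Borel–Cantelli. ∎

**Lemma 3** (Truncation). *Let $J$ be quasirandom, and let $J'$ be obtained by setting to zero the eigenvalues outside $[-3,3]$. Then $J'$ is quasirandom and $\|J-J'\|_{HS}=o(\sqrt N)$.*

*Proof.* For every $n$, the squared norm of the $i$-th column of $J^r-J'^r$ is at most $9^{-n}(J^{2r+2n})_{ii}$. This is at most $4^r(4/9)^n+o(1)$, uniformly in $i$. Let $n\to\infty$. ∎

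For a finite connected multigraph $G$, with loops allowed, put
$$t(G)=\frac1N\sum_{\phi:V(G)\to[N]}\ \prod_{uv\in E(G)}J_{\phi(u)\phi(v)}.$$
Let $t^0(G)$ be the same sum restricted to injective $\phi$. A *double tree* is a tree, possibly a single vertex, with every edge doubled. Double trees describe Wigner matrices in the theory of traffics [19], and sums of this kind are studied for deterministic matrices in [13].

**Lemma 4** (Double trees). *Let $J$ be quasirandom with $\|J\|\le3$, and let $G$ be connected with even degrees. Then $t^0(G)$ tends to $1$ if $G$ is a double tree, and to $0$ otherwise.*

*Proof.* Every cut of $G$ has even size, so $G$ is two-edge-connected. For such graphs, Mingo and Speicher [20] show that if the edges carry arbitrary matrices $M_e$, then
$$|t(G)|\le\prod_e\|M_e\|.\tag{2.1}$$
Let each edge carry a power $J^{r_e}$. We prove by induction on $|V|+|E|$ that $t(G)$ has a limit that does not depend on the sequence $J$. The graph without edges is trivial.

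A loop can be replaced by the constant $c_{r_e}$, by (1.1) and (2.1). A vertex of degree two can be summed out, which merges its edges. So assume that there are no loops and that all degrees are at least four.

Put $M_e=J^{r_e}-c_{r_e}I$. These matrices have bounded norms, and their entries are at most some $\eta=o(1)$ in absolute value. An identity matrix contracts its edge. Hence the sum with the matrices $M_e$ differs from $t(G)$ by sums over smaller graphs, and it suffices to show that it tends to zero.

Let $U$ be a minimal vertex set with exactly two boundary edges, or $U=V(G)$ if there is none. Then $|U|\ge2$, and every nonempty proper subset of $U$ has at least four boundary edges. A partition of $U$ into $n\ge2$ parts is therefore crossed by at least $2n-1$ edges of $G[U]$.

Delete one edge $e$ of $G[U]$. At least $2(n-1)$ crossing edges remain in every such partition, so by the Nash-Williams–Tutte theorem $G[U]-e$ has two edge-disjoint spanning trees. Fix the label of any one vertex of $U$. For either tree, the sum over the other labels of the product of squared entries is bounded, as one sees by removing leaves. Cauchy–Schwarz now gives
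$$\sum_{\text{other labels in }U}\ \prod_{uv\in E(G[U])}\big|(M_{uv})_{\phi(u)\phi(v)}\big|\le C\eta.$$
If $U=V(G)$ we are done. Otherwise, summing over $U$ with the labels of its two attachment points fixed defines a matrix $B$. Its absolute row and column sums are at most $C\eta$, so $\|B\|\le C\eta$. Replace $U$ and its two boundary edges by one edge carrying a product $M_{e'}BM_{e''}$, and apply (2.1). This completes the induction.

By Möbius inversion over vertex identifications, $t^0(G)$ also has a limit independent of $J$. We compute it for independent signs, which almost surely satisfy the hypotheses for large $N$. There $\mathbb E\,t^0(G)$ vanishes unless $G$ is loopless with even edge multiplicities, in which case it is $(1+o(1))N^{|V|-1-|E|/2}$. The exponent is zero for double trees and negative otherwise. Uniform integrability follows from (2.1). ∎

## 3 Local vectors

Fix a quasirandom $J$. Let $s\in\{\pm1\}^N$ be uniform, and put
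$$\hat J_{ij}=s_is_jJ_{ij},\qquad K_{ij}=s_is_jJ'_{ij}.$$
Note that $p_{\hat J}=p_J$ for every $s$. Let $\xi^1,\dots,\xi^L$ be independent standard Gaussian vectors in $\mathbb R^N$, and write $\xi_i=(\xi_i^1,\dots,\xi_i^L)$. In Sections 3 and 4, all randomness is auxiliary and $J$ is fixed.

**Definition 5** (Local vectors). A *diagram* is a connected multigraph $G$ with a root $o$ and a polynomial $f_v$ at each vertex. It defines the vector
$$x_i=\sum_{\substack{\phi\text{ injective}\\ \phi(o)=i}}\ \prod_{uv\in E(G)}K_{\phi(u)\phi(v)}\prod_{v}f_v(\xi_{\phi(v)}).$$
A *local vector* is a finite linear combination of such vectors, with data independent of $N$.

A sum in which labels may coincide splits into injective sums over glued graphs. Hence local vectors are closed under coordinatewise products and under multiplication by $K$.

Averaging over $s$ kills every diagram with a vertex of odd degree. By Lemma 4, the limit $\langle x\rangle=\lim N^{-1}\mathbb E\sum_ix_i$ exists. For a single diagram it is
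$$\langle x\rangle=\mathbf 1\{G\text{ is a double tree}\}\prod_v\mathbb Ef_v(\xi_1).\tag{3.1}$$

Moreover, $N^{-1}\sum_ix_i\to\langle x\rangle$ in $L^2$. Indeed, in the product of two diagram sums, the connected gluings contribute $O(N)$ in expectation. For the disjoint gluing, the averages over $s$ and $\xi$ factorize. The remaining deterministic sum differs from the product of two injective sums by connected gluings, which are again $O(N)$.

**Lemma 6** (Factorization). *Let $C$ be connected with even degrees, and attach a local vector $x^v$ to each vertex. Then*
$$\frac1N\,\mathbb E\sum_{\phi\text{ injective}}\ \prod_{uv\in E(C)}K_{\phi(u)\phi(v)}\prod_vx^v_{\phi(v)}\ \longrightarrow\ \mathbf 1\{C\text{ is a double tree}\}\prod_v\langle x^v\rangle.$$

*Proof.* By linearity, let $x^v$ come from one diagram $G_v$. Expand over gluings. By (3.1), only those that form a double tree survive.

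Each doubled edge of that tree is a cut, so $C$ contains both copies or neither. Thus $C$ is a double subtree. Deleting its edges leaves one component for each vertex $v$ of $C$, and $G_v$ lies in the component of $v$. So no further vertices are identified, and each $G_v$ is a double tree. Conversely, these conditions produce a double tree, and (3.1) factorizes. ∎

## 4 Thermodynamics of the layers

Let $D$ be a local vector with $\langle D^2\rangle=1$, regarded also as a diagonal matrix. Put $R^{(0)}=I$ and
$$R^{(r)}_{ij}=\sum_{\substack{i=i_0,i_1,\dots,i_r=j\\ \text{distinct}}}\ \prod_{a=1}^rK_{i_{a-1}i_a}D_{i_a}.$$
For a finite sequence $\gamma$ with $\sum_r\gamma_r^2=1$, let $R=\sum_r\gamma_rR^{(r)}$. Its diagonal entries equal $\gamma_0$.

**Lemma 7** (Single layer). *The local vector $v_i=(RR^T)_{ii}$ satisfies $\langle(v-1)^2\rangle=0$, and*
$$\frac1{2N}\,\mathbb E\operatorname{tr}(KDRR^TD)\to\langle D\rangle\sum_r\gamma_r\gamma_{r+1}.$$

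*Proof.* We apply Lemma 6 to unions of paths. The entry $v_i$ is a sum over pairs of self-avoiding paths from $i$ with a common endpoint. Their union is a double tree only when they coincide. Every vertex other than $i$ then carries $D^2$, so $\langle v\rangle=\sum\gamma_r^2=1$.

For $v^2$, the paths must coincide within each pair, and the two pairs can meet only at $i$. Hence $\langle v^2\rangle=1$.

The trace is a sum over an edge $ii'$, weighted by $D_iD_{i'}$, and two paths from $i$ and $i'$ with a common endpoint. The union is a double tree exactly when one path consists of the edge followed by the other path. The starting vertex of the longer path carries $D$, and all other vertices carry $D^2$. There are two choices for the longer path. ∎

We now stack the layers along a martingale. Martingale forms of the Parisi formula also appear in [21].

**Lemma 8** (Martingale bound). *Let $W$ be a Brownian motion on $[0,1]$. Let $U$ be progressively measurable and invariant under $W\mapsto-W$, with*
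$$\mathbb EU_t^2=1\ \text{ for a.e. }t,\qquad\Big|\int_0^1U_t\,dW_t\Big|=1\ \text{ a.s.}$$
*Put $\chi(t)=\mathbb EU_t$. Let $a:[0,1]\to[0,1]$ and $\lambda:[0,1]\to\mathbb R$ be bounded and measurable. Then every quasirandom $J$ satisfies*
$$\liminf_Np_J(\beta)\ge\int_0^1\Big[\beta a\chi+\lambda\sqrt{1-a^2}\,\chi-\frac{\lambda^2}{2}(1-t)\Big]dt.\tag{4.1}$$

*Proof.* Fix $\varepsilon\in(0,1)$. The constants in $O(\sqrt\varepsilon)$ below depend only on $\beta$ and $\sup|\lambda|$.

*Construction.* Divide $[0,1]$ into $L\ge1/\varepsilon$ equal intervals, and let $G_1,\dots,G_L$ be the normalized increments of $W$. For suitable $L$ there are even polynomials $d_\ell(G_1,\dots,G_{\ell-1})$, with $\mathbb Ed_\ell^2=1$, whose step process is within $\varepsilon$ of $U$ in $L^2(dt\otimes\mathbb P)$. To find them, use the density of adapted step processes and of polynomials, take even parts, and normalize. Then $\bar M=L^{-1/2}\sum_\ell d_\ell G_\ell$ is within $\varepsilon$ of a $\pm1$ variable in $L^2$.

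Approximate $a$ and $\lambda$ within $\varepsilon$ in $L^2$ by step functions with values $a_\ell\in[0,1)$ and $|\lambda_\ell|\le\sup|\lambda|$. Truncating and normalizing the sequence $\sqrt{1-a_\ell^2}\,a_\ell^r$ gives a finite unit sequence $\gamma^\ell$ with
$$\Big|\gamma_0^\ell-\sqrt{1-a_\ell^2}\Big|\le\varepsilon,\qquad\Big|\sum_r\gamma_r^\ell\gamma_{r+1}^\ell-a_\ell\Big|\le\varepsilon.$$
Define successively
$$D^\ell=d_\ell(g^1,\dots,g^{\ell-1}),\qquad g^\ell=R^\ell\xi^\ell,\qquad m^\ell=L^{-1/2}\sum_{j\le\ell}D^j\circ g^j.$$
Here $d_\ell$ acts coordinatewise, and $R^\ell$ is built from $D^\ell$ and $\gamma^\ell$. Write $m=m^L$ and $m^0=0$. Given $s$, the sequence $m^\ell$ is a martingale and is odd in $\xi$.

Given $s$ and the earlier layers, $g_i^\ell$ is a centered Gaussian of variance $v_i$. Lemma 7 and Cauchy–Schwarz give $\langle xv^n\rangle=\langle x\rangle$ for every local $x$. By induction,
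$$\langle f(g^1,\dots,g^\ell)\rangle=\mathbb Ef(G_1,\dots,G_\ell)\tag{4.2}$$
for all polynomials $f$. In particular $\langle(D^{\ell+1})^2\rangle=1$, as the next layer requires. Also, $m_i$ at a uniform site converges to $\bar M$ in law and in all moments.

Let $x$ be $m$ clipped coordinatewise to $[-1,1]$. Given $s$ and $\xi$, let $\sigma$ have independent signs with means $x_i$. Since $\mathbb E(\sigma_i-m_i)^2=\mathbb E[1-x_i^2+(x_i-m_i)^2]$, we get
$$\limsup_NN^{-1}\mathbb E|\sigma-m|^2\le2\varepsilon+\varepsilon^2.\tag{4.3}$$

*Energy.* The martingale property and Lemma 7 give
$$\frac1N\mathbb EH_K(m)\to\frac1L\sum_\ell\mathbb Ed_\ell\sum_r\gamma_r^\ell\gamma_{r+1}^\ell.\tag{4.4}$$
By (4.3) and $\|K\|\le3$, replacing $m$ by $\sigma$ costs $O(\sqrt\varepsilon)$.

We must also replace $K$ by $\hat J$. Given $s$, the vector $x$ has mean zero by oddness. The Gaussian Poincaré inequality gives $\mathbb E[xx^T|s]\preceq\mathbb E[\nabla x\nabla x^T|s]$, where $\nabla$ is the Jacobian in $\xi$. The matrix $\nabla x$ is $\nabla m$ with some rows set to zero. Therefore
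$$\big\|\mathbb E[\sigma\sigma^T|s]\big\|_{HS}\le\sqrt N+\mathbb E\big[\|\nabla m\nabla m^T\|_{HS}\,\big|\,s\big].$$
Differentiating a diagram marks one of its vertices, so the diagonal of $(\nabla m\nabla m^T)^2$ is a local vector. The right side thus has expectation $O(\sqrt N)$. By Lemma 3, $\mathbb EH_{\hat J}(\sigma)-\mathbb EH_K(\sigma)=o(N)$.

*Entropy.* For $\tau\in\mathbb R^N$ put
$$\Lambda(\tau)=\sum_\ell\Big[\frac{\lambda_\ell}{\sqrt L}\,\xi^\ell\cdot(\tau-m^{\ell-1})-\frac{\lambda_\ell^2}{2L}|\tau-m^{\ell-1}|^2\Big].$$
For fixed $\tau$ and $s$, integrating $\xi^L,\dots,\xi^1$ in turn gives $\mathbb Ee^{\Lambda(\tau)}=1$. Keeping only the term $\tau=\sigma$ and applying Jensen's inequality, we obtain
$$Np_J(\beta)=\log\mathbb E\sum_{\tau\in\{\pm1\}^N}e^{\beta H_{\hat J}(\tau)+\Lambda(\tau)}\ge\beta\,\mathbb EH_{\hat J}(\sigma)+\mathbb E\Lambda(\sigma).\tag{4.5}$$
By (4.3) and Cauchy–Schwarz, $\mathbb E\Lambda(\sigma)=\mathbb E\Lambda(m)+O(\sqrt\varepsilon)N$. The martingale property and (4.2) give
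$$\frac1N\mathbb E\,\xi^\ell\cdot(m-m^{\ell-1})=\frac{\mathbb E\operatorname{tr}(D^\ell R^\ell)}{N\sqrt L}\to\frac{\gamma_0^\ell\,\mathbb Ed_\ell}{\sqrt L},\qquad\frac1N\mathbb E|m-m^{\ell-1}|^2\to1-\frac{\ell-1}L.$$
Inserting these limits and (4.4) into (4.5) gives (4.1) up to $O(\sqrt\varepsilon)$. Let $\varepsilon\to0$. ∎

## 5 Martingale variables and Parisi functional

For a probability measure $\mu$ on $[0,1]$, let $\zeta(t)=\mu([0,t])$ and let $\Phi$ solve
$$\partial_t\Phi+\frac{\beta^2}2(\Phi_{xx}+\zeta\Phi_x^2)=0,\qquad\Phi(1,x)=\log2\cosh x.$$
The Parisi value is
$$P(\beta)=\min_\mu\Big[\Phi(0,0)-\frac{\beta^2}2\int_0^1t\zeta(t)\,dt\Big].$$
For atomic $\mu$, the bracket is the functional $A_P$ of [4]. From now on $\beta>0$, the measure $\mu$ is the minimizer, and
$$dX_t=\beta^2\zeta(t)\Phi_x(t,X_t)\,dt+\beta\,dW_t,\qquad X_0=0.$$
We use two known facts.

* The function $\Phi$ is even and convex in $x$, with bounded continuous $x$-derivatives of every positive order. The process $M_t=\Phi_x(t,X_t)$ satisfies $dM=\beta\Phi_{xx}\,dW$, and $\mathbb EM_t^2=t$ on the support of $\mu$. See [22] and [15, Section 2].
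* The support of $\mu$ is $[0,q]$ with $q<1$. For $\beta\le1$ it is classical that $q=0$. For $\beta>1$ this is [15, Theorem 1.1], and $q>0$.

Since $\zeta=1$ on $[q,1]$, we have $\Phi(q,x)=\log2\cosh x+\beta^2(1-q)/2$. If $q>0$, differentiating $\mathbb EM_t^2=t$ gives
$$\beta^2\,\mathbb E\Phi_{xx}(t,X_t)^2=1\qquad(0\le t\le q).\tag{5.1}$$

After time $q$ we use stochastic localization, as in the sampler of [23]. Let $B$ be a Brownian motion independent of $X_q$, and set
$$dY_u=\tanh Y_u\,du+dB_u,\qquad Y_0=X_q,\qquad b(u)=\mathbb E\operatorname{sech}^4Y_u.$$
The transition density of $Y$ from $x$ to $y$ is the heat kernel multiplied by $e^{-u/2}\cosh y/\cosh x$.

**Lemma 9** (Stability). *For all $u\ge0$, we have $\beta^2b(u)\le1$.*

*Proof.* This is trivial for $\beta\le1$, so let $q>0$. We first show that $X_q$ has density $\rho(x)\cosh x$ with $\rho$ even and log-concave, a property also found in [15].

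By Girsanov's theorem and the equation for $\Phi$, the law of $X$ on $[0,q]$ has the following density with respect to the law of $\omega=\beta W$:
$$\exp\int_0^q\zeta(t)\,d\Phi(t,\omega_t)=\exp\Big(\Phi(q,\omega_q)-\int\Phi(t,\omega_t)\,\mu(dt)\Big).$$
The first factor is a constant times $\cosh\omega_q$. The second is an even log-concave function of the path. Approximate the $\mu$-integral by finite sums and integrate out the other Gaussian coordinates. Prékopa's theorem gives the claim.

The function $\psi(z)=\int\rho(x)\operatorname{sech}^3(x+z)\,dx$ is then even and log-concave, so $\psi\le\psi(0)$. The transition density gives
$$b(u)=e^{-u/2}\,\mathbb E\psi(B_u)\le\psi(0)=b(0),$$
and $b(0)=\beta^{-2}$ by (5.1) at $t=q$. ∎

**Theorem 10** (Parisi lower bound without disorder). *Every quasirandom sequence $J$ satisfies, for all $\beta\ge0$,*
$$\liminf_Np_J(\beta)\ge P(\beta),\qquad\liminf_N\frac1N\max_\sigma H_J(\sigma)\ge e_0.$$
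*There are quasirandom sequences that attain all these bounds.*

*Proof.* The case $\beta=0$ is trivial. For $\beta>0$ we apply Lemma 8. On $[0,q]$ take $U_t=\beta\Phi_{xx}(t,X_t)$, $a=1$ and $\lambda=0$. The normalization of $U$ is (5.1), and this interval contributes $\beta^2\int_0^q\mathbb E\Phi_{xx}\,dt$.

Next, $d\tanh Y=\operatorname{sech}^2Y\,dB$, so $T(u)=\mathbb E\tanh^2Y_u$ has derivative $b(u)>0$. It increases from $q$ to $1$, because the transition density gives $\mathbb E\operatorname{sech}^2Y_u\le e^{-u/2}$. For $q\le t<1$, put $u=T^{-1}(t)$ and redefine $M_t=\tanh Y_u$. Realize $B$ by a deterministic time change of the increments of $W$ after time $q$. Then
$$dM_t=U_t\,dW_t,\qquad U_t=\frac{1-M_t^2}{\sqrt{b(u)}},\qquad\mathbb EU_t^2=1,\qquad\chi(t)=\frac{1-t}{\sqrt{b(u)}}.$$
The whole process $U$ is even in $W$, and $|M_1|=1$.

Take $a=\beta\sqrt b$, which is at most $1$ by Lemma 9, and $\lambda=\sqrt{(1-a^2)/b}$. This unbounded $\lambda$ is permitted: apply Lemma 8 to $\min(\lambda,n)$ and use monotone convergence. The integrand in (4.1) becomes
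$$\frac{\beta^2(1-t)}2+\frac{1-t}{2b(u)}.$$
Let $S(y)$ be the entropy of a sign with mean $y$. Since $S''(y)=-1/(1-y^2)$, Itô's formula gives
$$\int_q^1\frac{1-t}{2b(u)}\,dt=\frac12\int_0^\infty\mathbb E\operatorname{sech}^2Y_u\,du=\mathbb ES(M_q).$$
We have proved
$$\liminf_Np_J(\beta)\ge\beta^2\int_0^q\mathbb E\Phi_{xx}\,dt+\mathbb ES(M_q)+\frac{\beta^2}4(1-q)^2.\tag{5.2}$$

It remains to identify the right side. Put $I=\int_0^qt\zeta\,dt$. Itô's formula and $\mathbb EM_t^2=t$ give
$$\Phi(0,0)=\mathbb E\Phi(q,X_q)-\frac{\beta^2}2I,\qquad\mathbb EX_qM_q=\beta^2I+\beta^2\int_0^q\mathbb E\Phi_{xx}\,dt.$$
Since $\log2\cosh x=S(\tanh x)+x\tanh x$, it follows that
$$P(\beta)=\mathbb ES(M_q)+\mathbb EX_qM_q+\frac{\beta^2}2(1-q)-\beta^2I-\frac{\beta^2}4(1-q^2).$$
This equals the right side of (5.2).

The ground state bound follows from $N^{-1}\max H_J\ge(p_J(\beta)-\log2)/\beta$ as $\beta\to\infty$. Finally, independent signs are almost surely quasirandom, and they attain the bounds by [3, 6] and concentration. ∎

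## 6 The reverse inequality

We now show that even linear independence does not force equality. The plan is to start from a near ground state, find couplings that were invisible to its computation, and plant extra energy in them.

This is a form of quiet planting. Bandeira, Kunisky and Wein [24] gave evidence for quiet planting in the SK model against low-degree tests. Here every set of $k$ couplings will have exactly the unplanted law.

Let $A^0$ be a uniform sign matrix and $J^0=N^{-1/2}A^0$. "With high probability" means with probability tending to one. We may assume $\|J^0\|\le3$.

**Lemma 11** (Queries). *Fix $\delta\in(0,1/10)$ and $\eta>0$. There is a randomized procedure that sees $J^0$ only through a bounded number of adaptively chosen products $J^0v^1,\dots,J^0v^T$, and outputs two configurations $\sigma,\tilde\sigma$ that are among its queries. With high probability:*

* *both configurations have energy at least $(e_0-\eta)N$;*
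* *they differ at between $\delta N$ and $2\delta N$ sites;*
* *the types $(v_i^1,\dots,v_i^T)$ of the sites take at most $\sqrt N$ values.*

*Proof.* Run the construction of Lemma 8 with the martingale of Theorem 10. Inequality (4.5) at $\beta=0$ shows that $\mathbb E\Lambda(\sigma)\le N\log2$. So for $\beta$ large and $\varepsilon$ small, the limit (4.4) exceeds $e_0-\eta/2$.

Obtain $\tilde m$ by resampling $\xi^\ell$ for $\ell>(1-3\delta)L$. Then $\langle m\circ\tilde m\rangle=1-3\delta+O(1/L)$. Averages of local vectors concentrate, and $N^{-1}\sum_i(|m_i|-1)^2\le\varepsilon^2+o(1)$ with high probability. For $\varepsilon$ small, the signs of $s\circ m$ and $s\circ\tilde m$ therefore have the first two properties.

We next implement the construction by products with $K$. Write $x\equiv y$ if $\langle(x-y)^2\rangle=0$. This relation is preserved by $K$ and, through Cauchy–Schwarz, by multiplication with local vectors. Within one layer, put $x^r=R^{(r)}\xi^\ell$. Then $x^1=K(D\circ x^0)$, and we claim that
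$$x^{r+1}\equiv K(D\circ x^r)-\langle D\rangle\,D\circ x^{r-1}\qquad(r\ge1).$$
The $i$-th coordinate of $K(D\circ x^r)$ prepends $i$ to a self-avoiding path $j_0,\dots,j_r$. The terms in which $i$ is new give $x^{r+1}$. Those with $i=j_a$ and $a\ge2$ contain a cycle, so they are $\equiv0$ by (3.1).

Let $z$ collect the terms with $i=j_1$. Averaging over $\xi^\ell$ and applying Lemma 6 gives
$$\langle z^2\rangle=\langle D\rangle^2,\qquad\langle z\circ D\circ x^{r-1}\rangle=\langle D\rangle,\qquad\langle(D\circ x^{r-1})^2\rangle=1.$$
Hence $z\equiv\langle D\rangle D\circ x^{r-1}$, which proves the claim.

The resulting computation uses a bounded number $T$ of queries. Its intermediate vectors have bounded moments, so for any $\alpha>0$ their coordinates lie in $[-N^\alpha,N^\alpha]$ with high probability. Clip all coordinates to this interval, and round each query to multiples of $N^{-1/(4T)}$. On this box the polynomial operations are $N^{O(\alpha)}$-Lipschitz. For small $\alpha$, the output thus changes by $o(\sqrt N)$, and there are $O(N^{3/8})$ types. Adding $\sigma$ and $\tilde\sigma$ as queries multiplies their number by at most four. ∎

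We define a planted law $\nu$ on arrays $z\in\{\pm1\}^{n\times w}$, where $2\le w\le n$. It is a moment-matching construction of the kind used in [25]. Let $\kappa\in(0,1)$ satisfy $\kappa^2w\ge1$, and put $\theta=1/(5\kappa^2w)$.

Choose $u\in\{\pm1\}^w$ uniformly. Choose independent labels $\tau_1,\dots,\tau_n$, equal to $\pm1$ with probability $\theta/2$ each and to $0$ otherwise. Given these, the rows are independent.

* If $\tau_x\ne0$, the entries $z_{xy}$ are independent with means $\kappa\tau_xu_y$.
* If $\tau_x=0$, the row $z_x$ has density $g(z_x\circ u)$ with respect to the uniform law, where
$$g=1-\frac{\theta\kappa^2}{1-\theta}\,\mathsf e_2+\frac{\mathsf e_4}{w^2}$$
and $\mathsf e_j$ is the $j$-th elementary symmetric polynomial.

To see that $g>0$, write the sum of the arguments as $t\sqrt w$. Then $\mathsf e_2=w(t^2-1)/2$ and $\mathsf e_4\ge w^2(t^4-6t^2)/24$. Hence $g\ge1+(t^4-9t^2)/24>0$.

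**Lemma 12** (Exact independence). *There is an absolute constant $C\ge1$ with the following property. If*
$$\vartheta:=C\kappa\sqrt w\,(kn/w^2)^{1/8}\le\tfrac12,$$
*then some $k$-wise independent law $\nu'$ satisfies $\nu'\ge\nu/(1+2\vartheta^8)$.*

*Proof.* Norms and unmarked expectations refer to the uniform law. Note that $k\le w/256$.

*Fourier coefficients.* Given $u=(1,\dots,1)$, a product of $d$ distinct entries of one row has mean zero if $d$ is odd or $d=2$. Otherwise its mean lies in $[0,\kappa^d]$. Call a set $S$ of cells *admissible* if every column contains an even number of its cells and every nonempty row contains at least four. Averaging over $u$ shows that the Fourier coefficient $\hat\nu(S)$ lies in $[0,\kappa^{|S|}]$ and vanishes unless $S$ is admissible.

Let $F_j$ be the degree-$j$ part of the density of $\nu$. It vanishes for $1\le j<8$. For even $q$ and $m=qj\le w$, we claim that
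$$\|F_j\|_q\le(C_1\kappa\sqrt w)^j(mn/w^2)^{j/8}.\tag{6.1}$$

*Counting.* We have $\mathbb EF_j^q\le\kappa^m\mathcal N$, where $\mathcal N$ counts the tuples $(S_1,\dots,S_q)$ of admissible $j$-sets that cover each cell an even number of times.

First fix the set $I_a$ of nonempty rows of each $S_a$. Put $Q_x=\{a:x\in I_a\}$ and $t_x=|Q_x|$. Then $t_x\ne1$ and $\sum t_x\le m/4$. Below, products over $x$ run over the rows with $t_x>0$.

At each cell $(x,y)$, pair up the sets covering it, in increasing order. This encodes the tuple by $m/2$ distinct links $(x,y,\{a,a'\})$. Each pair $(a,y)$ occurs in an even number of links. With independent uniform signs $\epsilon_{ay}$, define
$$\Xi=\sum_{y\le w}\sum_{a<a'}\Gamma_{aa'}\epsilon_{ay}\epsilon_{a'y},\qquad\Gamma_{aa'}=\sum_{x\in I_a\cap I_{a'}}t_x^{-1/2}.$$
All terms in the expansion of $\mathbb E\,\Xi^{m/2}$ are nonnegative. Each tuple contributes $(m/2)!\prod_xt_x^{-d_x/4}$, where $d_x\ge4t_x$ is its total number of cells in row $x$. Since $t_x\le q$,
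$$\prod_xt_x^{d_x/4}\le q^{m/4}\prod_x(t_x/q)^{t_x}.$$
Moreover,
$$\sum_{a,a'}\Gamma_{aa'}^2=\sum_{x,x'}\frac{|Q_x\cap Q_{x'}|^2}{\sqrt{t_xt_{x'}}}\le\sum_{x,x'}|Q_x\cap Q_{x'}|=\sum_a|I_a|^2\le qj^2.$$
By hypercontractivity, $\Xi$ is a sum of $w$ independent centered variables of subexponential norm $O(j\sqrt q)$. As $m\le w$, Bernstein's inequality gives $\|\Xi\|_{m/2}=O(j\sqrt{qmw})$. Thus $\mathbb E\,\Xi^{m/2}/(m/2)!\le C_2^m(jw)^{m/4}$, and the number of tuples with the given row sets is at most
$$C_2^m(mw)^{m/4}\prod_x(t_x/q)^{t_x}.$$

Given $(t_x)$, there are at most $\prod_x(eq/t_x)^{t_x}$ choices of the row sets. At most $m/8$ of the $t_x$ are nonzero, so there are at most $2^{m/4}(8en/m)^{m/8}$ sequences $(t_x)$. Altogether $\mathcal N\le C_1^m(mw)^{m/4}(n/m)^{m/8}$, which gives (6.1).

*Correction.* We use duality and hypercontractivity as O'Donnell and Zhao do [26], with a different exponent at each level. A polynomial $f$ of degree at most $k$ satisfies $\|f\|_2\le e^k\|f\|_1$ [27, Theorem 9.22].

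For $j\le k$ take $q=2\lceil k/j\rceil$, so that $qj\le4k$. Interpolation gives $\|f\|_{q/(q-1)}\le e^{2k/q}\|f\|_1\le e^j\|f\|_1$. By Hölder's inequality and (6.1), for $C$ large enough,
$$|\mathbb E_\nu f-\mathbb Ef|\le\sum_{j\ge8}\vartheta^j\|f\|_1\le2\vartheta^8\|f\|_1.$$
The Hahn–Banach theorem provides a function $\varphi$ with $|\varphi|\le2\vartheta^8$ and $\mathbb E[f\varphi]=\mathbb E_\nu f-\mathbb Ef$ for all such $f$. The measure
$$\nu'=\frac{\nu+(2\vartheta^8-\varphi)\cdot\mathrm{unif}}{1+2\vartheta^8}$$
is nonnegative and agrees with the uniform law on all polynomials of degree at most $k$. ∎

**Theorem 13** (Failure of the upper bound). *There is $c>0$ such that, for every $k=k_N\le cN$, there is a random sign matrix $A$ with $k$-wise independent entries for which $J=N^{-1/2}A$ satisfies*
$$\mathbb P\Big(\max_\sigma H_J(\sigma)\ge(e_0+c)N\Big)\ge1-\frac{k}{2cN}-o(1).$$
*On this event, $p_J(\beta)\ge P(\beta)+c\beta-\log2$ for every $\beta$.*

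*Proof.* Run Lemma 11, with $\delta$ and $\eta$ chosen at the end. If its second or third conclusion fails, set $A=A^0$. Otherwise let $\Delta$ be the set where $\sigma$ and $\tilde\sigma$ differ.

By a fixed rule, group all but at most $\sqrt N$ sites of $\Delta$ into $w$ *column pairs*, the two sites of each pair having the same type. Then $\delta N/3\le w\le\delta N$. In the same way choose $n=\lfloor N/3\rfloor$ disjoint *row pairs* outside $\Delta$.

*The law of $A$.* Call the cell of a row pair $x=(i,i')$ and a column pair $y=(j,j')$ *active* if the corresponding submatrix of $A^0$ is
$$z^0_{xy}\begin{pmatrix}1&-1\\-1&1\end{pmatrix},\qquad z_{xy}^0=\pm1.$$
Changing the sign of an active cell, and of its transpose, changes no answer $J^0v^t$. By induction it changes none of the queries, pairs or active cells. Replacing the $z^0_{xy}$ by independent uniform signs therefore preserves the uniform law.

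Define $A$ by replacing them instead with an array $z$ drawn from the law $\nu'$ of Lemma 12, with
$$\kappa=27\sqrt N/w,\qquad\theta=w/(3645N).$$
Given $A^0$ and the randomness of the procedure, any $k$ entries of $A$ depend on at most $k$ entries of $z$. Hence $A$ is $k$-wise independent. Since $\vartheta^8\le C_\delta k/N$, it suffices to prove the energy bound with high probability when $z$ is drawn from $\nu$.

*Two uniform estimates.* Put $\Psi=\delta^{3/2}\sqrt{\log(1/\delta)}$. Hoeffding's inequality and union bounds give the following with high probability.

* At least $nw/9$ cells are active. For a fixed choice of pairs, cells are active independently with probability $1/8$, and there are only $e^{O(N\log N)}$ choices.
* Every $v\in\{0,\pm1\}^N$ with at most $2\delta N$ nonzero entries satisfies $|v\cdot J^0v|\le C\Psi N$. There are at most $(e/\delta)^{2\delta N}$ such vectors, and each form has variance $O(\delta^2N)$.

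Let $h=J^0\sigma$, so that $|h|\le3\sqrt N$. By the second estimate, flipping a set $S$ of at most $2\delta N$ spins of $\sigma$ changes $H_{J^0}$ by
$$-2\sum_{i\in S}h_i\sigma_i+O(\Psi N).\tag{6.2}$$

*The planted configuration.* Obtain $\sigma'$ from $\sigma$ as follows. In each column pair, flip one spin so that $\sigma'_j-\sigma'_{j'}=2u_y$. In each row pair with $\tau_x\ne0$, flip one spin so that $\sigma'_i-\sigma'_{i'}=2\tau_x$. With high probability at most $2\delta N$ spins are flipped.

Column sites are flipped with probability $1/2$, and row sites with probability $\theta/2$. Given $A^0$ and the procedure, the linear term in (6.2) has variance $O(N)$. Therefore, with high probability,
$$H_{J^0}(\sigma')\ge H_{J^0}(\sigma)-\sum_{j\in\Delta}h_j\sigma_j-3\theta N-O(\Psi N)-o(N).$$
By (6.2) with $S=\Delta$, the first two terms equal the mean of $H_{J^0}(\sigma)$ and $H_{J^0}(\tilde\sigma)$, up to $O(\Psi N)$. Finally,
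$$H_J(\sigma')-H_{J^0}(\sigma')=\frac4{\sqrt N}\sum_{(x,y)\text{ active}}(z_{xy}-z^0_{xy})\tau_xu_y.$$
This has conditional variance $O(N)$, since $\kappa=O(N^{-1/2})$. Its conditional mean is at least $4\theta\kappa nw/(9\sqrt N)=4\theta N-o(N)$. Combining these estimates with $\theta\ge\delta/11000$, we get
$$\frac1NH_J(\sigma')\ge e_0-\eta+\frac{\delta}{11000}-O(\Psi)-o(1),$$
where the constant in $O(\Psi)$ is absolute. Choose $\delta$ small, then $\eta$, then $c$. The statement on the pressure follows from $P(\beta)\le\beta e_0+\log2$. ∎

## 7 Conclusions and outlooks

The lower bound sought in [4] holds with no disorder at all: among couplings satisfying (1.1), the SK model has the smallest pressure at every temperature. For dense random signs, this half of the Parisi formula needs only $k$-wise independence with $k\to\infty$. The other half cannot be guaranteed unless $k$ is at least of order $N$. Since the matrices of Theorem 13 are quasirandom when $k\to\infty$, Theorem 10 cannot be turned into an equality on its class.

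We have not obtained a rate of convergence, and we do not know whether equality holds for the hypercube of Lemma 2(b). Our argument is also restricted to zero external field, which is used in the gauge transformation and in Lemma 9.

## References

1. G. Parisi, *Infinite number of order parameters for spin-glasses*, Phys. Rev. Lett. 43 (1979).
2. F. Guerra, *Broken replica symmetry bounds in the mean field spin glass model*, Comm. Math. Phys. 233 (2003).
3. M. Talagrand, *The Parisi formula*, Ann. of Math. 163 (2006).
4. S. Franchini, *Replica symmetry breaking without replicas*, arXiv:1610.03941.
5. S. Franchini, *Simplified Parisi Ansatz III: Constructive cavity method and ultrametricity*, arXiv:2610.34710.
6. P. Carmona, Y. Hu, *Universality in Sherrington–Kirkpatrick's spin glass model*, Ann. Inst. H. Poincaré Probab. Statist. 42 (2006).
7. P. M. Aronow, P. Lopatto, *Quantitative Parisi formulas and fluctuations in the Sherrington–Kirkpatrick model*, arXiv:2609.09103.
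8. E. Marinari, J.-C. Mourrat, G. Parisi, *The Edwards–Anderson model in large dimension*, arXiv:2612.39737.
9. A. Montanari, *Optimization of the Sherrington–Kirkpatrick Hamiltonian*, FOCS 2019.
10. A. El Alaoui, A. Montanari, M. Sellke, *Local algorithms for Maximum Cut and Minimum Bisection on locally treelike regular graphs of large degree*, arXiv:2111.06813.
11. R. Dudeja, Y. M. Lu, S. Sen, *Universality of approximate message passing with semirandom matrices*, Ann. Probab. 51 (2023).
12. T. Wang, X. Zhong, Z. Fan, *Universality of approximate message passing algorithms and tensor networks*, Ann. Appl. Probab. 34 (2024).
13. N. Gorini, C. Jones, D. Kunisky, L. Pesenti, *Universality of first-order methods on random and deterministic matrices*, arXiv:2604.11729.
14. A. Montanari, M. Ren, *Free energy of Ising models under a spectral condition*, arXiv:2608.06500.
15. P. Lopatto, *Full replica symmetry breaking in the Sherrington–Kirkpatrick model*, arXiv:2607.11756.
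16. E. Subag, *Following the ground states of full-RSB spherical spin glasses*, Comm. Pure Appl. Math. 74 (2021).
17. D. Jekel, J. S. Sandhu, J. Shi, *Potential Hessian ascent: the Sherrington–Kirkpatrick model*, SODA 2025.
18. G. Parisi, *D-dimensional arrays of Josephson junctions, spin glasses and q-deformed harmonic oscillators*, J. Phys. A 27 (1994).
19. C. Male, *Traffic distributions and independence*, Mem. Amer. Math. Soc. 267 (2020).
20. J. A. Mingo, R. Speicher, *Sharp bounds for sums associated to graphs of matrices*, J. Funct. Anal. 262 (2012).
21. J.-C. Mourrat, *Un-inverting the Parisi formula*, arXiv:2308.10715.
22. A. Auffinger, W.-K. Chen, *On properties of Parisi measures*, Probab. Theory Related Fields 161 (2015).
23. A. El Alaoui, A. Montanari, M. Sellke, *Sampling from the Sherrington–Kirkpatrick Gibbs measure via algorithmic stochastic localization*, FOCS 2022.
24. A. S. Bandeira, D. Kunisky, A. S. Wein, *Computational hardness of certifying bounds on constrained PCA problems*, ITCS 2020.
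25. I. Diakonikolas, D. M. Kane, A. Stewart, *Statistical query lower bounds for robust estimation of high-dimensional Gaussians and Gaussian mixtures*, FOCS 2017.
26. R. O'Donnell, Y. Zhao, *On closeness to k-wise uniformity*, arXiv:1806.03569.
27. R. O'Donnell, *Analysis of Boolean Functions*, Cambridge University Press, 2014.
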